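\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand\CC{\mathbb C}
\newcommand\M{\mathcal M}
\newcommand\X{\mathcal X}
\newcommand\K{\mathcal K}
\newcommand\E{\mathcal E}
\newcommand\g{\hat g}
\newcommand\eps{\varepsilon}
\newcommand\id{\mathrm{id}}
\title{Zariski density of the orbits of the planar three-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that, for arbitrary positive masses and all but countably many values of $hc^2$, every solution of the planar three-body problem with energy $h$ and angular momentum $c$ is either homographic or Zariski dense in its level. On these levels, no single motion other than those of Euler and Lagrange satisfies a new algebraic relation or can be expressed by quadratures. The proof uses the monodromy of variational equations along straight-line motions.
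\end{abstract}

\section{Introduction}

Three points with positive masses $m_1,m_2,m_3$ move in a plane under Newton's law. We take $m_1+m_2+m_3=1$. Let $q_k=(x_k,y_k)$ be the oriented side of their triangle opposite to the $k$-th body, and let $r_k$ be its length. Put $z_k=x_k+iy_k$ and $w_k=x_k-iy_k$. The vectors $z,w$ belong to
\[
E=\{a\in\CC^3\mid a_1+a_2+a_3=0\},\qquad
\langle a,b\rangle=\sum_k\frac{a_kb_k}{m_k},\quad a\wedge b=a_1b_2-a_2b_1 .
\]
The vectors $e_k=(\delta_{jk}-m_j)_{j=1}^3\in E$ satisfy $\langle e_k,a\rangle=a_k/m_k$ and $\sum m_ke_k=0$, and $\langle e_j,e_k\rangle=-1$ for $j\ne k$. We write $q=(z,w)$, $v=\dot q$, $Jq=(iz,-iw)$ and $q\cdot q'=\frac12(\langle z,w'\rangle+\langle w,z'\rangle)$. With gravitational constant $g$, the equations of motion are
\begin{equation}\label{eq:N}
\ddot q=gF(q),\qquad F=\nabla U=-\sum_k\frac{e_kq_k}{r_k^3},\qquad U=\sum_k\frac1{m_kr_k}.
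\end{equation}
Up to the factor $m_1m_2m_3$, the energy and the angular momentum are
\[
H=\tfrac12\,v\cdot v-gU,\qquad C=Jq\cdot v .
\]

We treat $z$ and $w$ as independent complex variables, as in \cite{AK}, and adjoin the distances, as in \cite{Co}. The phase space is then the eight-dimensional variety
\[
\M=\{(z,w,\dot z,\dot w,r)\mid r_k^2=z_kw_k\neq0\}.
\]
For $g=1$ the level $\M_{h,c}=\{H=h,\ C=c\}$ is irreducible of dimension six \cite[Section 2]{MPC}. The \emph{shape} of $q$ is $([z],[w])\in\mathbb P(E)^2$. A solution is \emph{homographic} if its shape is constant. The real homographic solutions are those of Euler and Lagrange.

Bruns \cite{Br} showed that the problem has no new algebraic first integral, see also \cite{JT}. Meromorphic non-integrability was obtained in \cite{Ts,BW,MP}. Maciejewski, Przybylska and Combot \cite{MPC} proved that the planar $n$-body problem is not integrable even on a single level $(h,c)\neq(0,0)$.

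These theorems concern the general solution. They leave room for particular solutions, or families of them, which obey algebraic relations and can be found explicitly. Whether the three-body problem has invariant algebraic subvarieties besides the known ones is Problem~3 in the list of Albouy, Cabral and Santos \cite{ACS}. One particular relation, a constant moment of inertia, was treated by Moeckel \cite{Mo} with the help of a computer. Generic polynomial foliations have no invariant subvarieties \cite{Jo,CP}, but this says nothing about a given system.

Our main result is the following.

\begin{theorem}\label{thm:1}
Let the masses be positive, and let $hc^2$ be transcendental over $\mathbb Q(m_1,m_2,m_3)$. Then every real or complex solution in $\M_{h,c}$ which is not homographic is Zariski dense in $\M_{h,c}$. Thus every proper invariant subvariety of $\M_{h,c}$ consists of homographic solutions.
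\end{theorem}

The statement is about every solution, periodic ones included, and no masses are excluded. A part of it holds without the arithmetic assumption.

\begin{theorem}\label{thm:2}
Let the masses be positive and $hc\ne0$. Then a solution in $\M_{h,c}$ is Zariski dense, or it lies in an invariant subvariety of dimension at most two modulo rotations.
\end{theorem}

Recall that a function is \emph{Liouvillian}, or expressible by quadratures, if it is obtained from constants by algebraic operations, integrals and exponentials.

\begin{corollary}\label{cor}
Under the assumptions of Theorem~\ref{thm:1}, consider any non-homographic solution. Its three mutual distances are algebraically independent functions of time. No non-constant rational function on $\M_{h,c}$, in particular no mutual distance, is Liouvillian along it.
\end{corollary}

This answers the question of \cite{ACS} for the plane, outside countably many values of $hc^2$. We do not settle it on the remaining levels, or in space. Some exception is necessary, since collinear and isosceles motions exist for $c=0$.

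Unlike \cite{MPC}, we cannot work near one chosen solution, because an unknown subvariety need not approach it. We rescale the subvariety instead, so that it approaches motions with $g=0$, and we continue nearby solutions along loops in complex time. The first-order obstruction is essentially Bruns' logarithmic one. The expansion of a return map in periods follows the Poincar\'e--Pontryagin method \cite{Fr}, and obtaining flows by iterating maps close to the identity is a known device, see \cite{LR}. The main work is to deal with every degenerate limit that can occur.

Let $d$ be the dimension, modulo rotations, of the Zariski closure of a solution. There are three cases.
\begin{enumerate}
\item If $d=5$, it remains to show that the angle of rotation is transcendental.
\item If $2\le d\le4$, the limiting lines fill the configuration space, and the first two variational equations give a contradiction.
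\item If $d=1$, we deform the orbit and let $hc^2\to\infty$. The limit is a line, or a Kepler pair with a third body which moves freely.
\end{enumerate}
The transcendence of $hc^2$ is used only for $d\le2$.

\section{Families of invariant subvarieties}

We regard $g$ as a coordinate on $\M\times\CC$. Equations \eqref{eq:N} are preserved by the three-dimensional torus $T$ of transformations
\[
(z,w,r,t,g)\mapsto(az,\ bw,\ \rho r,\ \sigma t,\ \rho^3\sigma^{-2}g),\qquad\rho^2=ab .
\]
It contains the rotations ($\rho=\sigma=1$), and it preserves $HC^2/g^2$.

\begin{definition}
A \emph{family} is a closed irreducible subvariety $\X\subset\M\times\CC$, invariant under the flow, on which $g\not\equiv0$. We put $\X_0=\X\cap\{g=0\}$. A subvariety is \emph{dominant} if its projection to the configurations $q$ is dense.
\end{definition}

All components of $\X_0$ have dimension $\dim\X-1$.

Let $X$ be the Zariski closure of a non-homographic solution with $hc\ne0$. Let $X^*$ be the closure of the union of its rotations, and put $d=\dim X^*-1$. Both varieties are irreducible and invariant.

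\begin{proposition}\label{pro:fam}
There is a $T$-invariant family of dimension $d+3$ containing $X\times\{1\}$.

Assume that $hc^2$ is transcendental over $\mathbb Q(m_1,m_2,m_3)$, and scale $c$ to $1$. Then $X^*$ is a member of an irreducible one-parameter algebraic system of subvarieties of levels $\M_{h,1}$, along which $h$ is not constant. These subvarieties have dimension $d+1$ and are invariant under the flow and rotations. In this case there is also a $T$-invariant family of dimension $d+4$ containing $X\times\{1\}$.
\end{proposition}

\begin{proof}
The first family is the closure of $T\cdot(X^*\times\{1\})$. For the second part, let $k_0$ be the algebraic closure of $\mathbb Q(m_1,m_2,m_3)$. The coefficients of the equations of $X^*$, together with $h$, form a generic point of a variety $B$ over $k_0$. Dimension and invariance persist over an open subset of $B$, and $h$ is not constant on $B$. Choose a curve in $B$ through the given point on which $h$ varies. The union of the corresponding subvarieties has dimension $d+2$, and its $T$-orbit has dimension $d+4$.
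\end{proof}

\section{Central configurations and algebraic shape curves}

Put $Aa=\sum_ke_ka_k/r_k^3$ for $a\in E$, so that $F=-(Az,Aw)$. The operators $a\mapsto e_ka_k$ are linearly independent, and their sum is the identity. A configuration is \emph{central} if $F(q)$ is a multiple of $q$.

\begin{lemma}\label{lem:cc}
There are finitely many central shapes. For a fixed $w$, the function $w\wedge Aw$ of $z$ is not identically zero, whatever the signs of the $r_k$.
\end{lemma}

\begin{proof}
If $q$ is central and $z\wedge w\ne0$, then $A$ is scalar and $r_1^3=r_2^3=r_3^3$. This leaves finitely many shapes. If $z=w$, then $z\wedge Az=\sum\pm(z\wedge e_k)/z_k^2$. This function has a pole at $z_k=0$, so it has finitely many zeros in $\mathbb P(E)$. Finally, $w\wedge Aw$ is a non-trivial combination of the functions $z_k^{-3/2}$.
\end{proof}

A homographic solution with $c\ne0$ has a central shape. Indeed, $z$ and $w$ are eigenvectors of the symmetric operator $A$, and $c\ne0$ gives $\langle z,w\rangle\ne0$. So these solutions form a two-dimensional subset of $\M_{h,c}$.

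\begin{proposition}\label{pro:dom}
Let $\X$ be a $T$-invariant family of dimension at least six, which contains a non-homographic solution and on which $C\not\equiv0$. Then $\X$ is dominant.
\end{proposition}

\begin{proof}
Otherwise the shapes of $\X$ fill a curve. Near a general point let $\phi(q)=0$ be its equation, with $\phi$ homogeneous of degree zero in $z$ and in $w$. Put $N=\phi'F$. On $\X$ we have $\phi=\phi'v=0$, and
\begin{align}
\phi''(v,v)+gN&=0,\label{eq:phi2}\\
\phi'''(v,v,v)+3g\phi''(v,F)+g\phi'F'v&=0.\label{eq:phi3}
\end{align}

Suppose that $\phi''$ vanishes on $\ker\phi'$ along the curve. Since $\phi''(Jq,v)=-\phi'Jv$, the space $\ker\phi'$ is $J$-invariant. So $[z]$ or $[w]$ is constant on the curve, and $N\not\equiv0$ by Lemma~\ref{lem:cc}.

Thus \eqref{eq:phi2} always defines a hypersurface in the seven-dimensional variety $\{\phi=\phi'v=0\}$, and $\X$ is locally one of its components. This hypersurface, and hence $\X$, is invariant under $v\mapsto v+sq$. Differentiate \eqref{eq:phi3} with respect to $s$ and use homogeneity and \eqref{eq:phi2}. The result is $6gN-3gN-2gN=0$. So $N=0$ on the curve, and $\phi''$ is not zero on $\ker\phi'$.

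Now $g$ is arbitrary on $\X$, and $v$ ranges over a plane $\Pi\ni q$ on which $\phi''$ vanishes. As the shape moves, $\Pi$ differs from the plane spanned by $q$ and $Jq$, on which $\phi''$ also vanishes. So $\phi''$ is non-degenerate on $\ker\phi'/\CC q$. The coefficient of $g$ in \eqref{eq:phi3}, together with $N'v=0$, gives $\phi''(v,F)=0$ for $v\in\Pi$. Therefore $F\in\Pi$. The form $v\mapsto Jq\cdot v$ is non-zero on $\Pi$, and it vanishes on $q$ and $F$. Thus all shapes of the curve are central, contrary to Lemma~\ref{lem:cc}.
\end{proof}

\section{Variational equations along lines}

For $g=0$ the solutions are \emph{lines} $q+tv$. For a line we put
\[
s_k(t)=z_k(t)w_k(t),\qquad\kappa_k=\dot z_k\dot w_k,\qquad c_k=z_k\dot w_k-\dot z_kw_k .
\]
The polynomial $s_k$ has leading coefficient $\kappa_k$ and discriminant $c_k^2$. If $\dot z_k=0$, we say that the zero of $z_k$ is at infinity. The zeros of $z_1,z_2,z_3$ are all equal if $[z]$ is constant, and all distinct otherwise. The same holds for $w$. A \emph{class} is a maximal set $\K$ of indices with $\kappa_k\ne0$ and proportional $s_k$.

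Let $R$ be the Riemann surface of $r_1,r_2,r_3$ over the $t$-plane with the zeros of the $s_k$ removed. A deck transformation $\sigma$ multiplies $r_k$ by a sign $\chi_k(\sigma)$. For a character $\chi$ and a cycle $\gamma$, we say that $\sum_\sigma\chi(\sigma)\sigma\gamma$ has character $\chi$. Forms of character $\chi$ keep their periods on this cycle up to a non-zero factor. Forms of other characters have zero period on it.

Continuation of solutions along a loop $\gamma\subset R$ defines a map $\Phi_\gamma$ of initial conditions. It is holomorphic near the line for small $g$, and it is the identity for $g=0$. We write $\Delta$ for the increments under $\Phi_\gamma$. Put $p_k=\oint_\gamma dt/r_k$, and call $\gamma$ \emph{null} if $p_1=p_2=p_3=0$.

If $\kappa_k=0$, then $dt/r_k$ is exact. Otherwise $p_k\sqrt{\kappa_k}\in2\pi i\mathbb Z$. So $\kappa_kp_k^2$ is locally constant on the space of lines, and a null loop remains null for nearby lines.

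\begin{lemma}\label{lem:var}
The term of order $g$ in $\Phi_\gamma$ is
\begin{equation}\label{eq:first}
\Delta v=0,\qquad\Delta q=\sum_{\kappa_k\ne0}p_ke_kv_k/\kappa_k .
\end{equation}
As $\gamma$ varies, these vectors span the same space as the vectors $a_\K=\sum_{k\in\K}e_kv_k/r_k^3$, where $\K$ runs over the classes.

If $\gamma$ is null, the term of order $g^2$ is the Hamiltonian field $\Delta q=\nabla_vG$, $\Delta v=-\nabla_qG$ of
\[
G=\sum_{j<k}G_{jk},\qquad G_{jk}=\oint_\gamma u_j\cdot u_k\,dt,\qquad u_k=-\int\frac{e_kq_k}{r_k^3}\,dt .
\]
If $c_jc_k\neq0$, then
\begin{equation}\label{eq:G}
G_{jk}=\frac2{c_jc_k}\oint_\gamma(\psi+\psi^{-1})\,dt,\qquad\psi=\frac{z_jw_k}{r_jr_k}.
\end{equation}
\end{lemma}

\begin{proof}
Put $P=\sum p_k/m_k$. At first order $\Delta v=\oint F\,dt=\nabla_qP=0$ and $\Delta q=-\oint tF\,dt=-\nabla_vP$. This is \eqref{eq:first}. The forms $dt/r_k$ with $\kappa_k\ne0$ have only simple poles. Those from different classes have different characters or different poles, so they are independent in cohomology. This gives the assertion about $a_\K$.

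The functions $u_k$ are single-valued on $R$. Put $u=\sum u_k$. The first-order perturbation of the position is $q^{(1)}=\int u\,dt$, and it is single-valued along a null loop. At second order $\Delta v=\oint F'q^{(1)}dt$ and $\Delta q=-\oint tF'q^{(1)}dt$. For any variation $\delta q+t\,\delta v$ of the line, integration by parts gives
\[
\delta q\cdot\Delta v-\delta v\cdot\Delta q=\oint\delta F\cdot q^{(1)}dt=-\delta\,\tfrac12\oint u\cdot u\,dt .
\]
The constants of integration in $u_k$ do not affect the last integral. If $c_k\ne0$, we can take $u_k=2e_k(z_k,-w_k)/(c_kr_k)$. Then $u_k\cdot u_k$ is constant, so the diagonal terms vanish, by continuity for all lines. Formula \eqref{eq:G} follows from $\langle e_j,e_k\rangle=-1$.
\end{proof}

The integrands of $G_{jk}$ and of its differential can be chosen with character $\chi_j\chi_k$. So on a cycle of character $\chi$ only the terms with $\chi_j\chi_k=\chi$ contribute to $dG$ at the given line. Such a cycle is null unless $\chi=\chi_l$ for some $l$ with $\kappa_l\ne0$.

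We need three residues. They are written up to non-zero numerical factors. At $t=\infty$, formula \eqref{eq:G} gives
\begin{align}
G_{jk}&=(\psi_\infty-\psi_\infty^{-1})\Bigl(\frac1{\kappa_jc_k}-\frac1{\kappa_kc_j}\Bigr)&&\text{if }\kappa_j\kappa_k\ne0,\label{eq:R1}\\
G_{jk}&=\frac{\psi_\infty-\psi_\infty^{-1}}{c_jc_k}\Bigl(\frac{z_j}{\dot z_j}-\frac{z_k}{\dot z_k}\Bigr)&&\text{if }\dot w=0,\ \dot z_j\dot z_k\neq0.\label{eq:R2}
\end{align}
The factor $\psi_\infty-\psi_\infty^{-1}$ is a unit times $\dot z\wedge\dot w$ in \eqref{eq:R1}, and a unit times $\dot z\wedge w$ in \eqref{eq:R2}.

For the third residue let all velocities be parallel to the $x$-axis. Suppose that $y_l=0$ and $\dot x_l\dot x_jy_j\ne0$, and let $t_l$ be the zero of $x_l$. Then $u_l$ is parallel to the $x$-axis and equals $\pm e_l/(\dot x_lx_l)$. The $x$-component of $u_j$ is $e_j/(\dot x_jr_j)$. So the residue at $t_l$ is
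\begin{equation}\label{eq:R3}
G_{lj}=\frac1{\dot x_l^2\,\dot x_j\,r_j(t_l)} .
\end{equation}

\begin{lemma}\label{lem:tan}
Let $\X$ be a family, and let $Y$ be a component of $\X_0$. The fields of Lemma~\ref{lem:var} are tangent to $Y$. In particular:
\begin{enumerate}
\item $Y$ contains, with a line $(q,v)$, the lines $(q+sa_\K,v)$;
\item if a function of $v$ vanishes on $Y$ and has gradient $\lambda$, then for every null loop the derivative $\partial_\lambda G$ with respect to $q$ in the direction $\lambda$ vanishes on $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\Phi_\gamma=\id+g^j\xi+O(g^{j+1})$ preserves $\X$. Take points of $\X$ with $0\ne g\to0$ which tend to a given point of $\X_0$, and for which $\arg g$ converges. Apply $\Phi_\gamma$ to them $\lfloor s|g|^{-j}\rfloor$ times, with $s>0$ small. The limits fill an arc of the complex orbit of $\xi$. So this orbit lies locally in $\X_0$, and $\xi$ is tangent to every component. The fields \eqref{eq:first} depend only on $v$, so their flows are translations.
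\end{proof}

We call a line \emph{regular} if $\dot z\wedge\dot w\neq0$, at least two $\kappa_k$ are non-zero, and no non-empty product of distinct $s_k$ is a square. This is an open condition, and it implies $c_1c_2c_3\neq0$.

\begin{proposition}\label{pro:reg}
If $\X_0$ contains a regular line, then $\dim\X\ge7$. If $\dim\X=7$, then no non-zero rational first integral on $\X$ has non-zero weight under a subgroup $\CC^*\subset T$ which preserves $\X$ and $g$.
\end{proposition}

\begin{proof}
Take a general line of a component $Y$ which contains regular lines, say with $\kappa_1\kappa_2\ne0$. Let $\lambda$ be conormal at $v$ to the set of velocities of $Y$. Lemma~\ref{lem:tan} and \eqref{eq:R1}, on a cycle of character $\chi_1\chi_2$, give
\[
\kappa_2c_1^2\,\partial_\lambda c_2=\kappa_1c_2^2\,\partial_\lambda c_1 .
\]
This identity persists under the translations by $e_1v_1$ and $e_2v_2$. The first keeps $c_1$ and changes $c_2$, because $\dot z\wedge\dot w\neq0$. The second does the opposite. Neither changes $\partial_\lambda c_k$. Hence $\partial_\lambda c_1=\partial_\lambda c_2=0$.

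If $\dot z_3\equiv0$ on $Y$, we could take $\lambda=(0,e_3)$, for which $\partial_\lambda c_1=m_1\dot z_1\ne0$. The same applies to $\dot w_3$. So $\kappa_3\neq0$, and by symmetry $\partial_\lambda c_3=0$. Thus each $\lambda_k$ is parallel to $v_k$. Since $\sum\lambda_k=0$, we get $\lambda\in\CC v$.

So the velocities of $Y$ form a set of dimension at least three. The three translations $e_kv_k$ are independent. Hence $\dim Y\ge6$.

Suppose that $\dim\X=7$ and that $f$ is an integral as in the statement. On the normalization of $\X$ take a prime divisor above $Y$. For suitable integers $N>0$ and $M$, the integral $f^Ng^{-M}$ has neither a zero nor a pole along it. Its restriction to the divisor is not constant, because its weight is not zero. A component of its level through a general point of the divisor gives a family of dimension six with a regular line. This contradicts the first part.
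\end{proof}

\section{Proof of the theorems}

\subsection{Case $d=5$}

Suppose that $X\ne\M_{h,c}$. Then $X$ is a hypersurface which meets a general orbit of rotations in a finite non-empty set. For a general point of the level let $f$ be the product of all $a\in\CC^*$ such that the rotation $(z,w)\mapsto(az,w/a)$ takes this point into $X$. Then $f$ is a rational first integral of non-zero weight under rotations.

The scalings with $a=b=\rho=\sigma$ sweep the level into the seven-dimensional family given by $H=h$, $C=cg$, and $f$ extends to it. By the implicit function theorem this family contains the general line with $H=h$, $C=0$. That line is regular. This contradicts Proposition~\ref{pro:reg}.

\subsection{Case $2\le d\le4$}

Proposition~\ref{pro:fam} gives a $T$-invariant family $\X$ of dimension six or seven on which $HC\not\equiv0$. Only for $d=2$ do we need its second part. By Proposition~\ref{pro:dom}, $\X$ is dominant. The integral $H$ has non-zero weight under the scalings of the Kepler problem, which preserve $g$. So $\X_0$ contains no regular line, by Proposition~\ref{pro:reg}.

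The following lemma is proved in Appendix~\ref{app:B}.

\begin{lemma}\label{lem:B}
Let $Y$ be a dominant component of $\X_0$ without regular lines. Then, up to the interchange of $z$ and $w$, we have $\dot w=0$ and $\dot z\wedge w=0$ on $Y$.
\end{lemma}

To reach a contradiction we construct a dominant component on which $\dot z\not\equiv0$ and $\dot w\not\equiv0$.

Fix a general configuration $(z^0,w^0)$. The fibre of $\X\cap\{g=1\}$ over it has positive dimension, so it contains a curve on which $H\not\equiv0$. On this curve there are points where $v\to\infty$ and $H$ stays away from zero. Rescaling time, we get points of $\X$ with $g\to0$ and $|H|\ge\mathrm{const}\,|g|$, which converge to a line with $v\ne0$. This line lies on a dominant component. By Lemma~\ref{lem:B} we can assume that it has $\dot z=w^0$ and $\dot w=0$.

Follow these solutions along a ray in the $t$-plane which avoids the zeros of $z_k^0+tw_k^0$. Fix a small $\varrho>0$ and a large $L$. As long as $|w-w^0|\le\varrho$ and $|t|\le L/|g|$, equations \eqref{eq:N} and a continuity argument give
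\[
|z_k|\asymp1+|t|,\qquad\ddot z=O\bigl(g(1+|t|)^{-1/2}\bigr),\qquad\ddot w=O\bigl(g(1+|t|)^{-3/2}\bigr).
\]
Hence $\dot z=w^0+o(1)$, $\dot w=o(1)$ and $w=w^0+t\dot w+o(1)$. If this lasted until $|t|=L/|g|$, then $gU=o(g)$ there. The energy integral would give $|\dot w|\ge\mathrm{const}\,|g|$, and so $|t\dot w|>2\varrho$ for large $L$. This is impossible.

So $|w-w^0|$ reaches $\varrho$ at a time $t_*$ with $t_*\to\infty$ and $|t_*|\le L/|g|$. Divide $z$ and $t$ by $t_*$. The new constant $gt_*^{1/2}$ tends to zero. Along a subsequence we obtain in $\X_0$ a line
\[
z=tw^0,\qquad w=w^0+tw^1,\qquad w^1\ne0 .
\]

The shapes of the non-dominant components of $\X_0$ lie on finitely many curves. If $w^1\wedge w^0\ne0$, the shapes of our line fill the curve $[z]=[w^0]$. This is not one of those curves, because $w^0$ is general.

If $w^1=\beta w^0$, the line has a single class. By Lemma~\ref{lem:tan}, $\X_0$ contains the lines
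\[
z=tw^0+sa,\qquad w=(1+\beta t)w^0+\beta sa,\qquad a=Aw^0,
\]
where $A$ is evaluated at $z=w=w^0$. By Lemma~\ref{lem:cc}, $a\wedge w^0\ne0$. So the shapes of these lines fill an open set.

In both cases we have the required component. This contradicts Lemma~\ref{lem:B}.

Homographic solutions have $d\le1$. So Theorem~\ref{thm:2} is proved, and only $d=1$ remains in Theorem~\ref{thm:1}.

\subsection{Case $d=1$}

Take the one-parameter system of Proposition~\ref{pro:fam}. Interchanging $z$ and $w$ if necessary, we can assume that $\nu=w_1/w_3$ varies along its orbits. The union of its members, modulo rotations, is a surface $\Sigma$ on which $h$ and $\nu$ are algebraically independent.

For a general $\nu_0$, a branch of $\Sigma$ above $(h,\nu)=(\infty,\nu_0)$ has coordinates $(\delta,\nu)$ with $h=\delta^{-N}$. Each of the finitely many non-zero rational functions on $\Sigma$ used below is a power of $\delta$ times a holomorphic unit.

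Let $P_\delta$ be the point with $\nu=\nu_0$. We rescale it by $T$ so that $w_3=1$, $\dot\nu=1$, and a $z_k$ of the largest order equals $1$. Then $d/dt$ is a unit times $\partial/\partial\nu$. Put $\Omega=\dot w_3/w_3$. For the linear forms $f$ in $w$ (upper sign) or in $z$ (lower sign) used below, we get
\begin{equation}\label{eq:Om}
\dot f/f=\pm\Omega+O(1),\qquad\ddot f/f=\Omega^2+O(1+|\Omega|).
\end{equation}
There are two possibilities as $\delta\to0$.

\emph{(a) No $z_k$ tends to zero.} If $\Omega$ or $g$ were unbounded, then by \eqref{eq:N} and \eqref{eq:Om} the limiting shape would be central for all $\nu$ near $\nu_0$. This is excluded by Lemma~\ref{lem:cc}. So $H$ and $C$ are bounded, and $HC^2/g^2\to\infty$ gives $g\to0$. Thus $P_\delta$ tends to a line with non-constant $[w]$.

\emph{(b) One $z_k$, say $z_3$, tends to zero.} Put $\mu=m_1+m_2$, $a_j=m_j/\mu$, and
\[
Z=a_2z_1-a_1z_2,\quad W=a_2w_1-a_1w_2,\quad z_3=\eps^2\zeta,\quad w_3=\omega,\quad r_3=\eps\rho,\quad g=\eps^3\g,
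\]
where $\eps\to0$ is chosen so that $\zeta(P_\delta)=1$. Equations \eqref{eq:N} become
\begin{equation}\label{eq:b}
\begin{aligned}
\ddot\zeta&=-\g\mu\zeta/\rho^3+\g\eps m_3(z_1/r_1^3+z_2/r_2^3),&\qquad\ddot Z&=O(\g\eps^3),\\
\ddot\omega&=-\g\mu\omega/\rho^3+O(\g\eps^3),&\ddot W&=O(\g\eps^3),
\end{aligned}
\end{equation}
with right-hand sides holomorphic in $\g$ and $\eps$. Compare $\ddot\omega/\omega$ with $\ddot Z/Z$ and use \eqref{eq:Om}. It follows that $\Omega$ is bounded, and then that $\g$ is bounded. So $P_\delta$ tends to a solution of \eqref{eq:b} with $\eps=0$ and non-constant $W/\omega$.

In both cases, algebraicity forces the nearby solutions to close up.

\begin{lemma}\label{lem:close}
Let $\gamma$ be a loop in time along which the limiting solution is closed. After $\gamma$ is replaced by a multiple, $\Phi_\gamma(P_\delta)$ is obtained from $P_\delta$ by a time shift and a rotation, both tending to the identity. In particular, every limiting direction of $\Phi_\gamma(P_\delta)-P_\delta$ is a combination of the flow and the infinitesimal rotation.
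\end{lemma}

\begin{proof}
The section $\{\nu=\nu_0,\ w_3=1\}$ is transversal to the flow and the rotations. Projecting $\Phi_\gamma$ on it gives a locally injective map which, in the limit, fixes the limit of $P_\delta$. So any given number of iterates of $P_\delta$ is defined for small $\delta$. They are points of $\Sigma$ with the same $h$ and $\nu$, and there are at most $D$ such points, with $D$ independent of $\delta$. Hence the iterate of order $D!$ fixes $P_\delta$.
\end{proof}

Passing to a multiple multiplies all periods by the same integer, so we do not mention it again. The next two lemmas are proved in Appendices~\ref{app:C} and~\ref{app:D}.

\begin{lemma}\label{lem:C}
Case (a) does not occur.
\end{lemma}

\begin{lemma}\label{lem:D}
Case (b) does not occur.
\end{lemma}

Together they complete the proof of Theorem~\ref{thm:1}.

\subsection{Proof of Corollary~\ref{cor}}

The level is dominant, so the first assertion follows from Theorem~\ref{thm:1}. By the same theorem, $\CC(\M_{h,c})$ embeds, as a differential field, in the field of meromorphic germs of $t$.

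We use the following theorem of Srinivasan \cite{Sr}. Let $L$ be a Liouvillian extension of $\CC$ with field of constants $\CC$. Then every differential field $K$ with $\CC\subsetneq K\subset L$ contains a non-constant solution of a linear homogeneous differential equation over $\CC$.

Suppose that the second assertion fails, and apply this to $K=L\cap\CC(\M_{h,c})$. Acting on the resulting function by a polynomial in $d/dt$, we get a rational $f$ with $\dot f=1$, or with $f\ne0$ and $\dot f=af$, $a\neq0$.

The level is smooth. Indeed, critical points of $(H,C)$ are relative equilibria, for which $hc^2$ is algebraic over the masses by Lemma~\ref{lem:cc}. The poles of $f$, and in the second case its zeros, form invariant hypersurfaces. By Theorem~\ref{thm:1} there are none.

So $f$ restricts to the Lagrange solution on this level, whose eccentricity $e$ is neither $0$ nor $1$. This solution is rational in $\exp(iu)$, where $u$ is the eccentric anomaly, and $t$ is proportional to $u-e\sin u$. Neither $t$ nor $\exp(at)$ is rational in $\exp(iu)$, a contradiction. \qed

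\appendix

\section{Exact forms and regularization}

\begin{lemma}\label{lem:ex}
Let $\varphi=\prod_{j=1}^N(s-b_j)^{n_j}$, with distinct $b_j$ and $n_j\in\frac12\mathbb Z\setminus\{0,1,2,\dots\}$, not all integers. Suppose that $\sum(n_j+1)\notin\{0,-1,-2,\dots\}$. If $p\ne0$ is a polynomial of degree less than $N-1$, then $p\varphi\,ds$ is not exact.
\end{lemma}

\begin{proof}
A primitive which is odd under $\varphi\mapsto-\varphi$ has the form $Q\prod(s-b_j)^{n_j+1}$ with a polynomial $Q$. Its degree at infinity is not zero. Comparing the degrees of the derivatives gives $\deg p=\deg Q+N-1$.
\end{proof}

Consider the Kepler problem $(\ddot\zeta,\ddot\omega)=-M(\zeta,\omega)/\rho^3$, $\rho^2=\zeta\omega$, with energy $2\E$. The Levi-Civita substitution \cite{LC}
\[
\zeta=\alpha^2,\qquad\omega=\beta^2,\qquad dt=\alpha\beta\,ds
\]
transforms it into
\begin{equation}\label{eq:LC}
\alpha''=\E\alpha,\qquad\beta''=\E\beta,\qquad2\alpha'\beta'-2\E\alpha\beta=M .
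\end{equation}
We use two consequences.

(K1) \emph{If a loop is closed in $s$, continuation along it is the identity for all nearby initial conditions and $M$.} Indeed, $\alpha,\beta,t$ are entire in $s$, and $dt/ds\neq0$ along the loop, so the loop stays closed in $s$. For a line, being closed in $s$ means that $\oint dt/\rho=0$.

(K2) With $\E$ as an additional variable, the transformed equations remain holomorphic at $\alpha\beta=0$ when holomorphic forces are added. So \emph{continuation twice around a simple zero of one $s_k$ is the identity, if the other forces are regular inside the loop.}

\section{Proof of Lemma~\ref{lem:B}}\label{app:B}

We work at a general line of $Y$. As $\dim Y\ge5$, we have $v\ne0$.

If the zeros of the $w_k$ are a permutation of three distinct zeros of the $z_k$, the shape lies on one of six fixed curves. So this does not happen at a general line. Consequently, if the $s_k$ are non-squares and pairwise non-proportional, then $s_1s_2s_3$ is not a square.

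\subsection*{Step 1. Every class has one element}

If $\{1,2,3\}$ is a class, the shape is constant along the lines, so $\dot z\wedge z=0$ on $Y$. Invariance under $a_\K$ gives $z\wedge Az=0$. This fails at a general configuration.

Let $\{1,2\}$ be a class. The ratio $b=r_1/r_2$ is constant along each line, and $b^2=\kappa_1/\kappa_2$. The shape is not constant, so $z_1,w_2$ have a common zero, and so have $z_2,w_1$. The translation by $e_1v_1+b^3e_2v_2$ must move the zeros of $z_1$ and $w_2$ equally. This gives
\[
(m_2-m_1b)\,\dot w_1/\dot w_2=(1-m_2)b^3-(1-m_1).
\]
The other pair gives the same equation with $\dot z_1/\dot z_2$. Their product is
\[
b^2(m_2-m_1b)^2=\bigl((1-m_2)b^3-(1-m_1)\bigr)^2 .
\]
This fails at $b=0$, so it has finitely many roots. Then $r_1/r_2$ is constant on $Y$, contrary to dominance.

Thus $Y$ is invariant under the translation by $e_kv_k$ whenever $\kappa_k\ne0$.

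\subsection*{Step 2. The case $\dot z\wedge\dot w\ne0$}

If two $\kappa_k$ are non-zero, their translations change all three $c_k$, so $c_1c_2c_3\neq0$. By Step 1 and the opening remark, the line is regular. This is excluded.

Otherwise we can assume that $\dot z_3=\dot w_2=0$ on $Y$, and $\kappa_1\neq0$. Normalize the line to $z_2=t+\vartheta$, $w_3=t-\vartheta$, and put $p=z_3w_2$. The residue of \eqref{eq:G} at infinity is a constant multiple of
\[
G_{23}=p^{-3/2}(p-\vartheta^2/2).
\]
If $\vartheta\neq0$, a null cycle of character $\chi_2\chi_3$ isolates this term. If $\vartheta=0$, a small circle traversed twice around $t=0$ does so, because the other two integrands are odd there.

Apply Lemma~\ref{lem:tan} with $\lambda=(0,e_3)$ and $\lambda=(e_2,0)$. We get
\[
m_2(2p-3\vartheta^2)+2(1-m_3)w_2\vartheta=0,\qquad m_3(2p-3\vartheta^2)-2(1-m_2)z_3\vartheta=0 .
\]
Since $p\ne0$, these equations give $\vartheta\ne0$ and
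\[
m_3(1-m_3)w_2+m_2(1-m_2)z_3=0 .
\]
The translation by $e_1v_1$ changes $(z_3,w_2)$ by a multiple of $(m_3,m_2)$. It does not preserve this relation, because $m_2m_3(2-m_2-m_3)>0$. So this case does not occur.

\subsection*{Step 3. The case $\dot z\wedge\dot w=0$ with $\dot z,\dot w\neq0$}

After a rotation all velocities are parallel to the $x$-axis. By dominance $y\ne0$. At least two $\dot x_k$ are non-zero, so $Y$ is invariant under all translations of $x\in E$.

Choose $0\ne V\in E$ with $\langle V,\dot x\rangle=0$. Lemma~\ref{lem:tan} applies to the displacement $\delta y=V$. If $[\dot x]\in\mathbb P(E)$ is constant on $Y$, it also applies to $\delta x=V$.

Suppose that $\dot x_jy_j\ne0$ and $\dot x_ky_k\ne0$. Let $D=t_j-t_k$ be the difference of the zeros of $x_j$ and $x_k$. We can let $D\to\infty$ within $Y$. For large $D$ the character $\chi_j\chi_k$ isolates $G_{jk}$, and its cycles are null. Take a cycle around one zero of $s_j$ and one zero of $s_k$. Between them
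\[
\psi+\psi^{-1}=\pm2+O\bigl(|t-t_j|^{-2}+|t-t_k|^{-2}\bigr).
\]
Since $c_k=2i\dot x_ky_k$, we obtain, locally uniformly in $y$,
\begin{equation}\label{eq:D}
G_{jk}=\mathrm{const}\cdot\frac D{\dot x_j\dot x_ky_jy_k}+O(1),\qquad\mathrm{const}\neq0 .
\end{equation}
By Cauchy's estimates we may differentiate this with respect to $y$. The displacement $\delta y=V$ gives
\begin{equation}\label{eq:V}
V_j/y_j+V_k/y_k=0 .
\end{equation}
At most one $\dot x_k$ and at most one $y_k$ vanish. So there are three possibilities.

If no $\dot x_ky_k$ vanishes, the three equations \eqref{eq:V} give $V=0$, a contradiction.

Suppose that only $\dot x_3y_3$ vanishes. Then $\dot x_3=0$, or else $y_3=0$ and \eqref{eq:V} gives $V_1=V_2$. In both cases $[\dot x]$ is constant and real, so $V\wedge\dot x\ne0$. Hence $\delta x=V$ changes $D$. But $G_{12}$ depends on $x$ only through $D$, and it is not constant by \eqref{eq:D}. This contradicts Lemma~\ref{lem:tan}.

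Finally, let $\dot x_3=y_1=0$. Again $[\dot x]$ is constant and real. Take a small circle around $t_1$, minus its copy on the other sheet of $r_2$. This cycle is null, and only $G_{12}$ contributes. By \eqref{eq:R3} it is proportional to $(\dot x_2^2D^2+y_2^2)^{-1/2}$. So $\delta x=V$ gives the same contradiction.

\subsection*{Step 4. The case $\dot w=0$}

The case $\dot z=0$ is symmetric. All loops are null, and Lemma~\ref{lem:tan} applies to every displacement of $z$.

If $[z]$ is not constant, choose $j,k$ with $\dot z_j\dot z_k\ne0$. The character $\chi_j\chi_k$ isolates $G_{jk}$, and \eqref{eq:R2} gives $\dot z\wedge w=0$. This is the assertion of the lemma.

If $[z]$ is constant, normalize $\dot z=z$, so that $c_k=-r_k^2$. Use a large circle traversed twice. All three terms \eqref{eq:R2} contribute. The derivative of their sum along a displacement $\lambda$ of $z$ is a non-zero multiple of
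\[
(\lambda\wedge z)(z\wedge w)\sum_kz_kr_k^3 .
\]
It does not vanish at a general configuration, so this case does not occur. \qed

\section{Proof of Lemma~\ref{lem:C}}\label{app:C}

By Lemma~\ref{lem:close}, all fields of Lemma~\ref{lem:var} are, at the limiting line, combinations of the flow and the rotation. The fields \eqref{eq:first} do not change $v$. So every $a_\K$ is a multiple of $v$.

The shape is not constant, so no class has three elements. Suppose that there are classes, and that each has one element. A class $\{k\}$ makes $\dot z$ and $\dot w$ non-zero multiples of $e_k$. Then all $\kappa_j\neq0$, and $\dot z$ is a multiple of each $e_j$. This is impossible. So either there is no class, or we can assume that $\{1,2\}$ is a class.

\subsection*{No class}

Then $\dot z=0$ or $\dot w=0$. Up to symmetry, $\dot w=0$ and $[z]$ is not constant. As in Step 4 above, we isolate one term \eqref{eq:R2}. The flow and the rotation preserve $\dot w=0$, so $\dot z\wedge w=0$. Normalize $\dot z=w$.

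Near this line, for $\dot w=0$, the function $G$ is a unit times $\dot z\wedge w$. So its field has $\Delta\dot z=\Delta w\ne0$. The flow changes neither $\dot z$ nor $w$, and a rotation gives $\Delta\dot z=-\Delta w$. This is a contradiction.

\subsection*{The class $\{1,2\}$}

The vectors $\dot z,\dot w$ are eigenvectors, with the same eigenvalue, of the non-scalar operator $a\mapsto e_1a_1/r_1^3+e_2a_2/r_2^3$. So they are parallel, and after a rotation all velocities are parallel to the $x$-axis. As $s_1,s_2$ are proportional and the shape is not constant,
\[
t_1=t_2,\qquad y_1/\dot x_1=-y_2/\dot x_2\ne0 .
\]

\emph{Suppose that $\dot x_3\ne0$.} Then $\{3\}$ is a class, and $\dot x$ is a multiple of $e_3$. The eigenvector condition and $\sum m_ke_k=0$ give $r_1^3=r_2^3$. Since $r_1/r_2=\pm m_1/m_2$, we have $r_1=r_2$, $m_1=m_2$ and $y_3=0$.

Take a small circle around $t_3=t_1$, minus its copy on the other sheet of $r_1$. This cycle is null. The terms $G_{13}$ and $G_{23}$ are equal by \eqref{eq:R3}, so $G$ is a non-zero multiple of $1/y_1$. Multiplying $y$ by a scalar changes $G$, but it changes neither $H$ nor $C=0$. So $dG$ is not a combination of $dH$ and $dC$. This is a contradiction.

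\emph{Suppose that $\dot x_3=0$.} We can take $\dot x=e_1-e_2=(1,-1,0)$. The eigenvector condition gives $r_1=r_2=:r$. The line is
\[
x=(t,-t,0),\qquad y=(-b/2,-b/2,b),\qquad r^2=t^2+b^2/4 .
\]
Let $\gamma$ be based at $t_0$ and go once around infinity on the sheet $r\sim t$. The first-order perturbation is, up to linear functions of $t$,
\[
x^{(1)}=\ell\,\dot x,\qquad y^{(1)}=(e_1+e_2)\frac{2r}b-e_3\frac{bt^2}{2r_3^3},\qquad\ell=\int_{t_0}^t\frac{dt}r .
\]
Put $\mu=m_1+m_2$. The $y$-component of the acceleration of $q_3$ is $g(Q+Q_3)$, where $Q=-m_3b/r^3$ and $Q_3=-\mu b/r_3^3$. The second variational equation is
\[
\ddot y_3^{(2)}=\frac{2\mu}{r_3^3}\,y_3^{(1)}+m_3\Bigl(\frac1{r^3}-\frac{3b^2}{4r^5}\Bigr)\bigl(y_1^{(1)}+y_2^{(1)}\bigr)+\ell\dot Q .
\]
We have $r=t+b^2/(8t)+\cdots$. So the coefficients of $1/t$ in the first two terms are $m_3Q_3$ and $-\frac12m_3Q_3$. Integration by parts gives $\oint\ell\dot Q\,dt=2\pi iQ(t_0)$. The linear functions which we omitted contribute no residue. Therefore
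\[
\Delta q=2\pi ig\,(v+o(1)),\qquad\Delta v=O(g^2),\qquad\Delta\dot y_3=2\pi ig^2\bigl(Q(t_0)+\tfrac12m_3Q_3+o(1)\bigr).
\]
By the first two formulae, the time shift in Lemma~\ref{lem:close} is $2\pi ig(1+o(1))$, and the angle of rotation is $O(g^2)$. As $v_3\to0$, they produce
\[
\Delta\dot y_3=2\pi ig^2\bigl(Q(t_0)+Q_3+o(1)\bigr).
\]
Hence $m_3=2$, which is false. \qed

\section{Proof of Lemma~\ref{lem:D}}\label{app:D}

We call $\zeta,\omega$ and their velocities \emph{inner} variables, and $Z,W$ and their velocities \emph{outer} variables. In the limit $Z,W$ are linear in $t$, and
\[
w_1=W-a_1\omega,\quad w_2=-W-a_2\omega,\quad r_1^2=Zw_1,\quad r_2^2=-Zw_2 .
\]
The leading perturbation in \eqref{eq:b} is the term $\g\eps m_3f$ in $\ddot\zeta$. Here $f=f_1+f_2$, and $f_j$ is a non-zero multiple of $Z^{-1/2}w_j^{-3/2}$.

A combination of the flow and the rotation which fixes the outer variables contains no rotation, because $Z\neq0$. It is zero if $(\dot Z,\dot W)\ne0$. So Lemma~\ref{lem:close} gives the following rule.

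\begin{quote}
(R) Suppose that the inner increment is $\eta(\xi+o(1))$ and the outer increment is $o(\eta)$, for some $0\ne\eta\to0$. Then $\xi$ is tangent to the inner flow. If $(\dot Z,\dot W)\ne0$, then $\xi=0$.
\end{quote}

The maps $\Phi_\gamma$ are holomorphic in $\g$, $\eps$ and the initial data. The outer increment is always divisible by $\g\eps^3$.

\subsection{Case $\g\to0$}

In the limit $\zeta$ and $\omega$ are linear in $t$. Any two of $w_1,w_2,\omega$ are non-proportional, so $\chi_1\ne\chi_2$. We write $\chi_3$ for the character of $\rho$. There are four cases.

\emph{1. $(\dot Z,\dot W)\ne0$ and $\dot\zeta\dot\omega\ne0$.} Take a loop with $\oint dt/\rho\ne0$. As in \eqref{eq:first}, the inner increment is $\g(\xi+o(1))$ with $\xi\neq0$. This contradicts (R).

\emph{2. $\dot Z\ne0$ and $\dot\zeta\dot\omega=0$.} By (K1) every $\Phi_\gamma$ is the identity at $\eps=0$. So the inner increment is $\g\eps(\xi+o(1))$, and (R) says that $f\,dt$ and $tf\,dt$ are exact. Since $\chi_1\neq\chi_2$, so are the forms $tf_j\,dt$. But $\dot w_j\ne0$ for some $j$, and then $tf_j\,dt$ has a non-zero residue at infinity.

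\emph{3. $\dot Z=0$ and $(\dot\zeta,\dot\omega)\ne0$, outside Case 1.} The forms $dt/r_1$ and $dt/r_2$ are exact. Take $j$ with $\dot w_j\ne0$, and a cycle of character $\chi_j\chi_3$. It is null, so the term of $\Phi_\gamma$ linear in $\g$ vanishes identically. By (K1), $\Phi_\gamma=\id$ at $\eps=0$. Hence the inner increment is $\g^2\eps(\xi+o(1))$, and the outer one is $O(\g^2\eps^3)$.

The force $f_j$ perturbs $\zeta$ by a non-zero multiple of $\g\eps w_j^{1/2}$. This enters the equation for $\omega$ through $\omega/\rho^3$. So the $\dot\omega$- and $\omega$-components of $\xi$ are non-zero multiples of the periods of
\[
\varphi\,dt\quad\text{and}\quad t\varphi\,dt,\qquad\varphi=\omega^{-1/2}\zeta^{-5/2}w_j^{1/2}.
\]
By (R), the first form is exact, and so is the second when $\dot\omega=0$.

If $\dot\omega=0$, then $\dot\zeta\ne0$, and $t\varphi\,dt$ has a non-zero residue at infinity.

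If $\dot\omega\ne0$, we can choose $j$ so that $w_j$ is not proportional to $\zeta$. Indeed, $\dot\zeta\ne0$ implies $\dot W=0$ here, so both $\dot w_j$ are non-zero. The exponents of $\varphi$ are then $(-\frac12,-\frac52,\frac12)$, $(-3,\frac12)$ or $(-\frac12,\frac12)$. By Lemma~\ref{lem:ex}, $\varphi\,dt$ is not exact.

\emph{4. $\dot Z=\dot\zeta=\dot\omega=0$.} Then $\dot W\ne0$. Let $\gamma$ be a large circle traversed twice. For the moment, give the forces along the three sides independent constants $\g_1,\g_2,\g_3$. By (K2), $\Phi_\gamma-\id$ is divisible by $\g_1\g_2$. In \eqref{eq:b} each of $\g_1,\g_2$ comes with a factor $\eps$, and with a factor $\eps^3$ in the equations for $\omega,Z,W$.

The quadratic term of $\Phi_\gamma$ is $g^2$ times the field of $G_{12}$, which is holomorphic at $z_3=0$. By \eqref{eq:R2}, with $z$ and $w$ interchanged, $G_{12}$ is a unit times $\dot w\wedge z$ for $\dot z=0$. The limit has $z_3=\dot w_3=0$. So there $\Delta z$ is a non-zero vector orthogonal to $z$, that is, a non-zero multiple of $e_3$. Thus $\Delta z_3\ne0$.

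Next consider the coefficient of $\g_1\g_2\g_3\eps^2$ in $\Delta\dot\omega$. It comes from the second derivative of $\omega^{-1/2}\zeta^{-3/2}$ with respect to $\zeta$. It is a non-zero multiple of $\oint\sqrt{w_1w_2}\,dt$. This integral is not zero, because $w_1,w_2$ have different zeros.

Altogether, with constants $B_1,B_2\ne0$,
\[
\Delta\zeta=\g^2\eps^4(B_1+o(1))+O(\g^3\eps^2),\qquad\Delta\dot\omega=\g^3\eps^2(B_2+o(1))+O(\g^2\eps^6),
\]
while the outer increment is $O(|\g^2\eps^6|+|\g^3\eps^4|)$. Since $\dot W\ne0$, the time shift and the rotation in Lemma~\ref{lem:close} obey the last bound. Hence so do $\Delta\zeta$ and $\Delta\dot\omega$. The formula for $\Delta\dot\omega$ then gives $\g=O(\eps^4)$, and the formula for $\Delta\zeta$ gives a contradiction.

\subsection{Case $\g\not\to0$}

The inner limit is a Kepler motion \eqref{eq:LC} with $M=\mu\lim\g\ne0$. By (K1), for a loop closed in $s$ the inner increment is $\eps(\xi+o(1))$, and (R) applies.

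\emph{5. $\dot Z=\dot W=0$.} Then $W\ne0$, and $\omega$ is not constant. The Kepler problem has the integrals
\[
c_*=\zeta\dot\omega-\dot\zeta\omega,\qquad c_*\dot\zeta-2M\zeta/\rho .
\]
Under the perturbation their derivatives are, at leading order, proportional to $\omega f$ and $(c_*-\omega\dot\zeta)f$. By (R), the forms $\omega f\,dt$ and $(c_*-\omega\dot\zeta)f\,dt$ have zero periods on loops closed in $s$. The number $b=\beta'^2-\E\beta^2$ is constant.

If $b\ne0$, write $\alpha=B_1\beta+B_2\beta'$. Then $M=2B_1b$, so $B_1\ne0$, and
\[
dt=B_1\omega\,ds+\tfrac12B_2\,d\omega,\qquad ds=\frac{d\omega}{2\sqrt{\omega(\E\omega+b)}} .
\]
The form $\omega f\,d\omega$ is exact. Choose $j$ with $w_j$ not proportional to $\E\omega+b$. Consider the form
\[
\omega^{3/2}(\E\omega+b)^{-1/2}w_j^{-3/2}\,d\omega .
\]
Cycles with its character are closed in $s$, and on them the period of $\omega f\,dt$ is a non-zero multiple of the period of this form. By Lemma~\ref{lem:ex} this form is not exact, a contradiction.

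If $b=0$, then $\E\ne0$, $\beta'=\sqrt\E\,\beta$ and $\alpha=B_1/\beta+B_2\beta$, with $M=-4\E B_1$. We find
\[
(c_*-\omega\dot\zeta)\,dt=(3B_1-B_2\omega)(B_1+B_2\omega)\,\frac{d\omega}\omega .
\]
So $(c_*-\omega\dot\zeta)f_1\,dt$ has a non-zero residue at $\omega=0$. A cycle of character $\chi_1$ around this point is closed in $s$, and it gives a contradiction.

\emph{6. $(\dot Z,\dot W)\ne0$.} One of $Z/\dot Z$, $W/\dot W$ equals $t+\mathrm{const}$ in the limit. It is a rescaled rational function on $\Sigma$, so $t$ is an algebraic function of $\nu$. Hence $\omega$ is an algebraic function of $t$. For $\E\ne0$, $\omega$ is non-constant and periodic in $t$, which is impossible.

So $\E=0$. After normalization $\omega=s^2$, and $dt$ is proportional to $s(s-s_0)\,ds$. Thus $t$ is a cubic in $s$ without a linear term, and the same holds for whichever of $Z,W$ is not constant.

The ratio $w_1/w_2$ is not a square in $\CC(s)$. For constant $W$, the two polynomials have simple and different zeros. For cubic $W$, a common zero of odd order would have to be $s=0$, as $w_1+w_2=-s^2$. It would be triple for both, which is again incompatible with $w_1+w_2=-s^2$. So the characters of $f_1$ and $f_2$ differ.

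By (R), $\xi=0$. Take the symplectic product of $\xi$ with a solution $(\delta\zeta,\delta\omega)$ of the variational equation of the Kepler problem. It follows that $f_j\,\delta\omega\,dt$ is exact for $j=1,2$. We use two solutions.

The first is $\delta\omega=\dot\omega$, so that $sf_j\,ds$ is exact. The second is the variation of $\E$. For $\beta=\sinh(\sqrt\E s)/\sqrt\E$ and the corresponding $\alpha$, differentiation at $\E=0$ and fixed $t$ gives
\[
\delta\omega=\bigl(\tfrac13-\tfrac2{15}\bigr)s^4+O(s^3).
\]
So in this case $\delta\omega\,dt/ds$ has degree six.

Suppose that $Z$ and $W$ are both cubic. Up to constant factors,
\[
f_1=Z^{-1/2}W^{-3/2}\bigl(1+\tfrac32a_1\omega/W+\cdots\bigr),\qquad f_2=Z^{-1/2}W^{-3/2}\bigl(1-\tfrac32a_2\omega/W+\cdots\bigr).
\]
For the second solution the residues at infinity are therefore proportional to $B_1+a_1B_2$ and $B_1-a_2B_2$, with $B_2\ne0$. They cannot both vanish.

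Suppose that $W$ is constant and $Z$ is cubic. Then $Zw_j$ has at least three distinct zeros for some $j$. By Lemma~\ref{lem:ex}, $sf_j\,ds$ is not exact.

Finally, suppose that $Z$ is constant and $W$ is cubic. Choose $j$ such that $w_j$ has a non-zero term in $s^2$. If its zeros are simple, Lemma~\ref{lem:ex} applies again. Otherwise $w_j$ is proportional to $(s-b_1)^2(s-b_2)$, where $b_1\ne b_2$ and $b_1(b_1+2b_2)=0$. The residue of $sf_j\,ds$ at $b_1$ is a non-zero multiple of $b_1+4b_2$, which does not vanish.

Every case leads to a contradiction, and the lemma is proved. \qed

\begin{thebibliography}{99}
\bibitem{ACS} A.~Albouy, H.~E.~Cabral, A.~A.~Santos, Some problems on the classical $n$-body problem, \emph{Celestial Mech. Dynam. Astronom.} 113 (2012), 369--375.
\bibitem{AK} A.~Albouy, V.~Kaloshin, Finiteness of central configurations of five bodies in the plane, \emph{Ann. of Math.} 176 (2012), 535--588.
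\bibitem{BW} D.~Boucher, J.-A.~Weil, Application of J.-J.~Morales and J.-P.~Ramis' theorem to test the non-complete integrability of the planar three-body problem, \emph{IRMA Lect. Math. Theor. Phys.} 3 (2003), 163--177.
\bibitem{Br} H.~Bruns, \"Uber die Integrale des Vielk\"orper-Problems, \emph{Acta Math.} 11 (1887), 25--96.
\bibitem{Co} T.~Combot, A note on algebraic potentials and Morales--Ramis theory, \emph{Celestial Mech. Dynam. Astronom.} 115 (2013), 397--404.
\bibitem{CP} S.~C.~Coutinho, J.~V.~Pereira, On the density of algebraic foliations without algebraic invariant sets, \emph{J. Reine Angew. Math.} 594 (2006), 117--135.
\bibitem{Fr} J.-P.~Fran\c coise, Successive derivatives of a first return map, application to the study of quadratic vector fields, \emph{Ergodic Theory Dynam. Systems} 16 (1996), 87--96.
\bibitem{Jo} J.-P.~Jouanolou, \emph{\'Equations de Pfaff alg\'ebriques}, Lecture Notes in Math. 708, Springer, 1979.
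\bibitem{JT} E.~Julliard-Tosel, Bruns' theorem: the proof and some generalizations, \emph{Celestial Mech. Dynam. Astronom.} 76 (2000), 241--281.
\bibitem{LC} T.~Levi-Civita, Sur la r\'egularisation du probl\`eme des trois corps, \emph{Acta Math.} 42 (1920), 99--144.
\bibitem{LR} F.~Loray, J.~C.~Rebelo, Minimal, rigid foliations by curves on $\mathbb{CP}^n$, \emph{J. Eur. Math. Soc.} 5 (2003), 147--201.
\bibitem{MP} A.~J.~Maciejewski, M.~Przybylska, Non-integrability of the three-body problem, \emph{Celestial Mech. Dynam. Astronom.} 110 (2011), 17--30.
\bibitem{MPC} A.~J.~Maciejewski, M.~Przybylska, T.~Combot, Non-integrability of the $n$-body problem, arXiv:2502.01426.
\bibitem{Mo} R.~Moeckel, A computer-assisted proof of Saari's conjecture for the planar three-body problem, \emph{Trans. Amer. Math. Soc.} 357 (2005), 3105--3117.
\bibitem{Sr} V.~R.~Srinivasan, Liouvillian solutions of first order nonlinear differential equations, \emph{J. Pure Appl. Algebra} 221 (2017), 411--421; arXiv:1512.03615.
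\bibitem{Ts} A.~Tsygvintsev, The meromorphic non-integrability of the three-body problem, \emph{J. Reine Angew. Math.} 537 (2001), 127--149.
\end{thebibliography}

\end{document}
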